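\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\cD}{\mathcal D}

\title{Cluster Leaping: Exact Simulation of Reaction Networks\\ at a Cost Polylogarithmic in the Population Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A stochastic reaction network in volume $V$ makes of order $V$ jumps per unit time. Gillespie's algorithm visits every jump, tau-leaping is biased, and the fastest general exact methods known to us need of order $\sqrt V$ operations per unit time. We give an exact algorithm that needs $O(\log^5V)$ expected operations per unit time when concentrations are bounded. It applies to every non-explosive network with mass-action or rational kinetics, from every initial state, including states in which some species are rare or absent. For reactions of bounded order the cost is polynomial in the number of species. The algorithm groups reactions into clusters and samples the combined effect of all clusters without listing them. A variant gives access to the whole trajectory at cost $V^{o(1)}$ per query.
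\end{abstract}

\section{Introduction}

Continuous-time Markov processes are the standard models for interacting populations in chemistry, systems biology and epidemiology \cite{wilkinson}. Their transition probabilities are rarely available, so they are mostly studied by simulation. This paper asks how cheaply they can be simulated without time-discretisation error.

The basic example is a reaction network with $d$ species. Its state $X_t\in\N^d$ counts the molecules of each species. Reaction $j$ consumes $\alpha_j\in\N^d$ and produces $\beta_j\in\N^d$. Under mass-action kinetics in volume $V\ge1$, the jump $x\to x-\alpha_j+\beta_j$ has rate
\begin{equation}\label{eq:mass}
a_j(x)=V\kappa_j\varphi_{\alpha_j}(x),\qquad
\varphi_\alpha(x)=V^{-|\alpha|}\prod_{i=1}^d(x_i)_{\alpha_i},
\end{equation}
where $(x)_k=x(x-1)\cdots(x-k+1)$ and $|\alpha|=\sum_i\alpha_i$. With of order $V$ molecules, there are of order $VT$ jumps up to time $T$.

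Gillespie's algorithm \cite{gillespie77} is exact but generates each jump. For large $V$ one usually turns to tau-leaping \cite{gillespie01}, which freezes the rates over a time step, or to a diffusion approximation \cite{kurtz}. Both are biased. Multilevel methods remove the bias from expectations \cite{anderson}, but they still simulate some paths jump by jump.

For diffusions, the removal of discretisation error has been studied in depth, starting with the exact algorithm \cite{beskos}. Fearnhead, \L atuszy\'nski, Roberts and Sermaidis \cite{cis} posed the problem for general continuous-time Markov processes. Their continuous-time importance sampler corrects a tractable proposal at random times. It is unbiased, but its weights can be negative and their variance grows with the horizon. Uniformly elliptic diffusions with bounded smooth coefficients can now be sampled exactly at finite expected cost \cite{bjl}. For jump processes finite cost is automatic, and the corresponding question is whether exactness requires a cost that grows like a power of $V$.

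Monomolecular networks can be solved explicitly \cite{jahnke}. For networks with interactions, Mjolsness et al.\ \cite{mjolsness} accelerate Gillespie's algorithm by rejection sampling. Berenbrink et al.\ \cite{berenbrink} simulate population protocols on $M$ agents in batches in which no agent is used twice. By the birthday problem these batches have length of order $\sqrt M$. Petrack and Doty \cite{petrack} extend this to general mass-action networks. They simulate $\ell$ reactions among $M$ molecules in time $O(\ell/\sqrt M)$ for $\ell\ge M^{5/4}$, and $O(\ell/M^{2/5})$ for $M\le\ell\le M^{5/4}$. To our knowledge, $\sqrt V$ per unit time is the best general bound, up to logarithmic factors.

In this paper we replace $\sqrt V$ by $\log^5V$. Suppose that each reaction has at most $b$ reactants and $b$ products, and that $1+|X_t|/V\le c$ on $[0,T]$. Write $\kappa=\sum_j\kappa_j$. Our algorithm, which we call \emph{cluster leaping}, returns an unweighted exact draw of $X_T$ in
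\begin{equation}\label{eq:headline}
O\big(d^{2b+1}\,(1+\kappa c^{\,b-1}T)\,\log^5(2cV)\big)
\end{equation}
expected operations, with a constant depending only on $b$. No species has to be abundant, and no mixing or non-degeneracy condition is imposed. Theorem~\ref{thm:main} also covers unbounded populations and rational kinetics, such as Michaelis--Menten and Hill rates.

Several ingredients are classical. Sparse interaction graphs consist mostly of small trees \cite{erdos}, a fact used to prove propagation of chaos \cite{graham}. Component counts of many random structures are conditioned Poisson variables \cite{arratia94}, which is the basis of Boltzmann sampling \cite{duchon}. We impose the conditioning by the device of Arratia and DeSalvo \cite{arratia16}. We handle time ordering with Atkinson's recursion for linear extensions of trees \cite{atkinson}, and sample from it by the recursive method \cite{flajolet}. Multinomial counts are used for random trees in \cite{devroye12}. Padding a network with inert molecules appears in \cite{petrack}, and rational probabilities are produced by repeated trials in \cite{mossel}. The new step is to sample the \emph{joint effect} of all the time-ordered clusters from one table of polylogarithmic size.

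Section~\ref{sec:intuition} derives the method informally. Section~\ref{sec:setup} defines it for a generic urn chain, and Section~\ref{sec:generic} proves exactness and bounds the cost. Sections~\ref{sec:networks} and~\ref{sec:main} do the same for reaction networks. Section~\ref{sec:ext} treats whole trajectories, and Section~\ref{sec:disc} discusses the limits of the results.

\section{Intuitive derivation: from tau-leaping to clusters}\label{sec:intuition}

This section is motivation only and is not used in the proofs.

\subsection*{Freezing the rates}

Over a step of length $h$, tau-leaping fires reaction $j$ a Poisson number of times, with mean $ha_j(x)$. This is the analogue for jump processes of the frozen-coefficient proposal in \cite{cis}. The mean is typically wrong by order $Vh^2$, and the standard deviation is of order $\sqrt{Vh}$. The proposal and the target therefore separate once $h\gg V^{-1/3}$. Reweighting this proposal cannot be expected to allow steps of constant length.

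\subsection*{Clusters}

Tau-leaping errs because a product of one reaction can take part in another during the same step. Link two reactions whenever this happens, and call the connected groups \emph{clusters}. If $h$ is a small constant, the links form a subcritical random graph. Its clusters have size $O(\log V)$, and on average only boundedly many of them contain a cycle.

We add inert molecules and null reactions so that the total event rate does not depend on the state. The probability of a history then factorises over its clusters. The numbers of clusters of the various kinds become independent Poisson variables, conditioned on using exactly the molecules that are present. The molecules that do not react can absorb this constraint, and so rejection sampling succeeds with probability bounded away from zero.

\subsection*{Counting clusters without listing them}

There are too many kinds of cluster to draw a Poisson variable for each. However, a tree can be generated one branch at a time. To generate a branch we need to know very little: the species and direction of the link joining it to its parent, and how many of its reactions come before and after the parent. This leaves $O(\log^2V)$ descriptions per species. All branches with the same description, in all clusters, can be processed by a single multinomial draw.

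\section{Setup and the cluster leaping algorithm}\label{sec:setup}

\subsection{Notation and cost}

Let $\N=\{0,1,\dots\}$. For a nonnegative vector, $|\cdot|$ is the sum of the entries. Write
\[
p(j;y)=e^{-y}y^j/j!,\qquad p^*(y)=\max_jp(j;y),
\]
with $0^0=1$ and $p(j;y)=0$ for $j<0$.

We use the usual real-arithmetic model of random variate generation. An \emph{operation} is an arithmetic operation, a comparison, a rounding, an evaluation of $\exp$, $\log$ or $\log\Gamma$, or a draw from a uniform, Poisson, binomial or gamma law. The last three can be generated from uniforms in expected time bounded uniformly in their parameters \cite[Chapters IX and X]{devroye86}. A multinomial draw with $j$ categories takes $O(j)$ operations.

\subsection{Setup}

An urn holds $M$ balls, each with one of $q$ colours. Its state is the vector $n\in\N^q$ of colour counts. Fix $r$ with $2\le r\le M$. In an \emph{interaction}, an ordered $r$-tuple of distinct balls is chosen uniformly. If their colours are $\rho^-\in\{1,\dots,q\}^r$, they are recoloured $\rho^+$ with probability $\pi(\rho)$, where $\rho=(\rho^-,\rho^+)$. Thus $\sum_{\rho^+}\pi(\rho)=1$ for every $\rho^-$. A pair $\rho$ with $\pi(\rho)>0$ is a \emph{rule}, and $R\ge q$ is the number of rules. Population protocols are the case $r=2$. In Sections~\ref{sec:setup} and~\ref{sec:generic}, constants depend only on $r$.

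A \emph{diagram} $D$ consists of $k=k(D)\ge1$ \emph{gates}, numbered $1,\dots,k$, and some \emph{wires}. Each gate carries a rule $\rho$. It has $r$ numbered input ports, coloured by $\rho^-$, and $r$ numbered output ports, coloured by $\rho^+$. A wire joins an output port to an input port of the same colour on a later gate. Each port has at most one wire, and a port without a wire is \emph{free}. We require the multigraph of gates and wires to be connected.

Let $u(D)\in\N^q$ count the free input ports by colour. There are $rk-|u(D)|$ wires. Hence $|u(D)|\le(r-1)k+1$, with equality exactly when $D$ is a tree.

Given a finite sequence of interactions, make each one a gate, and join consecutive appearances of each ball by a wire. The connected components are the \emph{clusters}. Numbering the gates of a cluster in time order turns it into a diagram $D$, whose free inputs correspond to the $|u(D)|$ balls that it uses. The \emph{census} $(N_D)$ records the number of clusters with each diagram.

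\subsection{The algorithm}

Let $\theta_0=e^{-2r}/(4q)$. For a state $n$ and $0<\theta\le\theta_0$, put
\begin{equation}\label{eq:param}
z=\theta M^{1-r},\qquad \mu=z\,(M)_r,\qquad y=e^{-r\theta}n,
\end{equation}
and
\begin{equation}\label{eq:lambda}
w_D=\frac{z^{k(D)}}{k(D)!}\prod_{\text{gates of }D}\pi(\rho),\qquad
\lambda_D=w_D\prod_{i=1}^qy_i^{u_i(D)}.
\end{equation}
Let $\cD$ consist of all tree diagrams, together with all other diagrams that have $|u(D)|\le M$. We shall see in the proof of Lemma~\ref{lem:accept} that $\lambda_*=\sum_{D\in\cD}\lambda_D$ is finite.

\begin{description}
\item[Algorithm 1:] \emph{One leap.}
\item[\it Input:] a state $n$ and $\theta\in(0,\theta_0]$.
\item[\it Iterate:] Until acceptance,
\begin{enumerate}
\item for independent $N_D\sim\mathrm{Poisson}(\lambda_D)$, $D\in\cD$, sample jointly the vector $U=\sum_DN_Du(D)$ and the total number $G_\rho$ of gates with each rule $\rho$;
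\item accept with probability $\prod_{i=1}^qp(n_i-U_i;y_i)/p^*(y_i)$.
\end{enumerate}
\item[\it Output:] the counts $(G_\rho)$ and $L=\sum_\rho G_\rho$.
\end{description}

Lemmas~\ref{lem:exc} and~\ref{lem:trees} show how to perform step 1 without generating all the $N_D$. The counts $G_\rho$ determine the change of state.

The length $L$ of a leap is random. To stop at a prescribed point, declare some of the rules to be \emph{ticks}. The next algorithm runs the urn up to its $\ell$th tick. If every rule is a tick, it performs exactly $\ell$ interactions.

\begin{description}
\item[Algorithm 2:] \emph{Cluster leaping.}
\item[\it Input:] a state $n$ and a number $\ell$ of ticks.
\item[\it Iterate:] While $\ell>0$,
\begin{enumerate}
\item run Algorithm 1 with $\theta=\theta_0\min(1,\ell/M)$;
\item if $L\le\ell$, update $n$ according to $(G_\rho)$ and subtract the number of ticks from $\ell$; otherwise discard the leap.
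\end{enumerate}
\item[\it Output:] the state $n$.
\end{description}

\section{Exactness and cost of generic cluster leaping}\label{sec:generic}

\subsection{Exactness of one leap}

\begin{lemma}\label{lem:census}
Run the urn from $n$ for an independent $\mathrm{Poisson}(\mu)$ number of interactions. The probability of a given census $(N_D)$ is
\begin{equation}\label{eq:census}
e^{-\mu}\prod_{i=1}^q(n_i)_{U_i}\prod_D\frac{w_D^{N_D}}{N_D!},\qquad U=\sum_DN_Du(D).
\end{equation}
Given the census, all interleavings of the clusters are equally likely.
\end{lemma}

\begin{proof}
Label the balls and fix their initial colours. A history is a list of $L$ tuples of balls together with the rules applied to them. Its probability is
\[
e^{-\mu}\frac{\mu^L}{L!}\,(M)_r^{-L}\prod\pi(\rho)=e^{-\mu}\frac{z^L}{L!}\prod\pi(\rho),
\]
which depends only on its census.

To count the histories with a given census, first regard the copies of each diagram as distinguishable. There are $\prod_i(n_i)_{U_i}$ ways to assign distinct balls of the right colours to the free inputs. The wires then determine the ball at every port. There are $L!/\prod_Dk(D)!^{N_D}$ ways to interleave the copies. Since gates and ports are numbered, a cluster matches its diagram in only one way. Each history is therefore obtained exactly $\prod_DN_D!$ times, and both claims follow.
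\end{proof}

\begin{prop}\label{prop:exact}
Conditionally on acceptance, the family $(N_D)$ in Algorithm 1 has the law \eqref{eq:census}. In particular $L\sim\mathrm{Poisson}(\mu)$, and given $L$ the output is distributed as the rule counts of $L$ interactions started from $n$. The acceptance probability is
\begin{equation}\label{eq:acc}
e^{\mu-|y|-\lambda_*}\prod_{i=1}^q\frac{y_i^{n_i}}{n_i!\,p^*(y_i)}.
\end{equation}
\end{prop}

\begin{proof}
For all $n_i,U_i\in\N$,
\[
y_i^{U_i}\,p(n_i-U_i;y_i)=e^{-y_i}\frac{y_i^{n_i}}{n_i!}\,(n_i)_{U_i}.
\]
A census supported on $\cD$ is proposed with probability $e^{-\lambda_*}\prod_iy_i^{U_i}\prod_Dw_D^{N_D}/N_D!$. Hence the probability that it is proposed and accepted is the product of \eqref{eq:census} and \eqref{eq:acc}. Diagrams outside $\cD$ need more than $M$ balls, so they have probability zero under \eqref{eq:census}. Summing over censuses completes the proof.
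\end{proof}

\subsection{Cost of one leap}

Let $K=\lceil\log_2M\rceil$. Call a tree diagram with at most $K$ gates \emph{small}, and call the other diagrams in $\cD$ \emph{exceptional}. The two classes contribute independently to step 1. We generate the exceptional clusters individually.

\begin{lemma}\label{lem:exc}
The variables $N_D$ for all exceptional $D$ can be generated in $O(R)$ expected operations. The total number of gates in these clusters has moments of all orders, bounded in terms of $r$ and the order. Moreover, $\sum\lambda_D\le r$, where the sum is over the non-tree diagrams in $\cD$.
\end{lemma}

\begin{proof}
Whether $D$ is exceptional depends only on $k=k(D)$ and $v=|u(D)|$. For each exceptional pair $(k,v)$, perform a Poisson number of independent trials, with mean
\[
\nu(k,v)=\frac{|y|^v\,z^k\,(v)_r^k}{v!\,k!}.
\]
In a trial, colour $v$ labelled balls independently with probabilities $y_i/|y|$, and run $k$ interactions on these balls alone. Keep the result if it is a single cluster using all $v$ balls. A diagram $D$ with these parameters corresponds to $v!$ labelled outcomes. Each has probability
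$|y|^{-v}\prod_iy_i^{u_i(D)}\cdot(v)_r^{-k}\prod\pi(\rho)$.
By Poisson thinning, the retained counts are independent Poisson variables with means $\lambda_D$.

Put $s=(r-1)k+1-v\ge0$, so that $rk=v+k+s-1$ and $v\le rk$. Since $|y|\le M$, and both $v^v/v!$ and $v^k/k!$ are at most $e^v$,
\begin{equation}\label{eq:nu}
\nu(k,v)\le M^{1-s}\theta^k\,\frac{v^v}{v!}\,\frac{v^k}{k!}\,v^{s-1}
\le\Big(\frac vM\Big)^{s-1}(e^{2r}\theta)^k.
\end{equation}
For non-trees, $s\ge1$ and $v\le M$, so $\nu(k,v)\le4^{-k}$. Their total mass is at most $\sum_krk4^{-k}\le r$. For trees with $k>K$, we have $\nu(k,v)\le M4^{-k}\le2^{-k}$.

The trials can therefore be generated by thinning a Poisson process with intensity $2^{-k}$ on $\{(k,v):k\ge1,\ 1\le v\le rk\}$. Each point costs $O(kR)$ operations. The bounds on the cost and on the moments follow, since $\sum_kk^j2^{-k}<\infty$ for every $j$.
\end{proof}

There may be of order $M$ small clusters. The next lemma is the main step.

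\begin{lemma}\label{lem:trees}
The contribution of the small diagrams to $(U,(G_\rho))$ can be sampled exactly in $O(RK^4)$ operations.
\end{lemma}

\begin{proof}
Give a diagram the \emph{weight} $k(D)!\,\lambda_D$. This is the product of a factor $z\pi(\rho)$ for each gate and a factor $y_i$ for each free input of colour $i$.

\emph{A table of weights.} Fix a rule $\rho$, a nonempty set $S$ of its $2r$ ports, and $s,t\in\N$ with $s+t<K$. Consider the tree diagrams with $s+1+t$ gates in which gate $s+1$, the \emph{root}, has rule $\rho$ and has no wire at a port outside $S$. Let $F(\rho,S,s,t)$ be their total weight, omitting the factor $z\pi(\rho)$ of the root and the factors of its input ports outside $S$.

Suppose that $|S|\ge2$, and let $e$ be the first port in $S$. Separate the branch attached at $e$ from the other branches. To rebuild the diagram from these two parts, we must interleave their gates before the root, and also their gates after the root. Hence
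\begin{equation}\label{eq:rec1}
F(\rho,S,s,t)=\sum_{s'\le s,\ t'\le t}\binom s{s'}\binom t{t'}
F(\rho,\{e\},s',t')\,F(\rho,S\setminus\{e\},s-s',t-t').
\end{equation}

If $S=\{e\}$, then $F$ depends on $(\rho,e)$ only through the colour $i$ of $e$ and whether $e$ is an input or an output. Denote the two cases by $F^{\rm in}(i,s,t)$ and $F^{\rm out}(i,s,t)$. When $s=t=0$ the port is free, so
\[
F^{\rm in}(i,0,0)=y_i,\qquad F^{\rm out}(i,0,0)=1.
\]
When $s+t\ge1$, the port is wired to a port $e'$ of a gate with some rule $\rho'$. Delete the root and make that gate the new root. It is among the first $s$ remaining gates if $e$ is an input, and among the last $t$ if $e$ is an output. Writing $\bar e'$ for the set of all ports other than $e'$, we obtain
\begin{align}
F^{\rm in}(i,s,t)&=\sum_{(\rho',e')}\ \sum_{0\le s'<s}z\pi(\rho')\,F(\rho',\bar e',s',s+t-1-s'),\label{eq:rec2}\\
F^{\rm out}(i,s,t)&=\sum_{(\rho',e')}\ \sum_{0\le t'<t}z\pi(\rho')\,F(\rho',\bar e',s+t-1-t',t').\label{eq:rec3}
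\end{align}
In \eqref{eq:rec2}, $e'$ ranges over the output ports of $\rho'$ with colour $i$. In \eqref{eq:rec3} it ranges over the input ports with colour $i$.

Order the entries lexicographically by $(s+t,|S|)$. Each recursion refers only to strictly smaller entries. In total there are $O(RK^4)$ terms in \eqref{eq:rec1} and $O(RK^3)$ in \eqref{eq:rec2}--\eqref{eq:rec3}. So the table can be filled in $O(RK^4)$ operations.

\emph{Sampling one tree.} A \emph{token} at an entry stands for a diagram counted by that entry, drawn with probability proportional to its weight. All terms are nonnegative, and the decompositions above are bijective with multiplicative weights. A token can therefore be resolved by choosing a term of its recursion with probability proportional to that term, and placing an independent token at each entry occurring in it. A term of \eqref{eq:rec2} or \eqref{eq:rec3} adds one to $G_{\rho'}$. A token at $F^{\rm in}(i,0,0)$ adds one to $U_i$, and a token at $F^{\rm out}(i,0,0)$ is discarded. The interleavings in \eqref{eq:rec1} do not affect these counts and need not be sampled.

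\emph{Sampling all trees.} Let $S_0$ be the set of all ports. For $k\le K$, the number of small clusters with $k$ gates whose first gate has rule $\rho$ is Poisson with mean
\[
z\pi(\rho)\,F(\rho,S_0,0,k-1)/k!.
\]
Draw these numbers independently. Add each to $G_\rho$, and place that many tokens at $F(\rho,S_0,0,k-1)$. Now visit the entries in decreasing order, storing only the number of tokens at each. When an entry is visited, all its tokens have arrived. They choose terms independently with the same probabilities, so one multinomial draw resolves all of them. The cost is proportional to the number of terms in the table, however many tokens there are.
\end{proof}

\begin{lemma}\label{lem:accept}
Each proposal in Algorithm 1 is accepted with probability at least $e^{-r-2}$.
\end{lemma}

\begin{proof}
We first compute the total mass of the trees. Count a lone ball of colour $i$ as a tree with no gates and mass $y_i$. Let $A$ be the sum of the masses of all trees, each multiplied by its number of balls. Let $B$ be the same sum with the number of gates instead.

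Sum out the colours, using $\sum_{\rho^+}\pi(\rho)=1$ at the gates in reverse time order. A tree with $v$ labelled balls and $k$ labelled gates then has mass $|y|^vz^k/(v!\,k!)$. Thus $A$ and $B$ are values of exponential generating functions. A marked ball belongs to a set of gates. In each of them it occupies one of $r$ positions, and the other $r-1$ positions carry trees with a marked ball. A marked gate carries $r$ such trees. Hence
\[
A=\psi(A),\qquad B=zA^r,\qquad\text{where }\psi(a)=|y|\exp(rza^{r-1}).
\]
Iterating $\psi$ from $0$ sums over trees of increasing height, so $A$ is the least nonnegative fixed point. By \eqref{eq:param}, $\psi(M)=M$ and $\psi'(M)=r(r-1)\theta<1$. Since $\psi$ is convex, it has no smaller fixed point. Therefore $A=M$ and $B=\theta M$.

Every tree has $v-(r-1)k=1$, so the total mass of the trees is $A-(r-1)B$. By Lemma~\ref{lem:exc},
\[
|y|+\lambda_*\le M-(r-1)\theta M+r.
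\]
Also $p^*(n_i)=e^{-n_i}n_i^{n_i}/n_i!$, which gives $\prod_iy_i^{n_i}/n_i!=e^{M-r\theta M}\prod_ip^*(n_i)$. So \eqref{eq:acc} is at least
\[
e^{\mu-\theta M-r}\prod_{i=1}^q\frac{p^*(n_i)}{p^*(y_i)}.
\]
Here $\theta M-\mu=\theta M\{1-(M)_r/M^r\}\le\theta r^2/2\le1$. The function $p^*(x)=p(\lfloor x\rfloor;x)$ is continuous, and between integers its logarithmic derivative is $\lfloor x\rfloor/x-1\ge-1/x$. So $xp^*(x)$ is nondecreasing, and each ratio in the product is at least $e^{-r\theta}$. This also holds when $n_i=0$. Since $qr\theta\le1$, the result follows.
\end{proof}

\subsection{The complete algorithm}

\begin{theorem}\label{thm:urn}
Suppose that, at every state reachable before the $\ell$th tick, the next interaction is a tick with probability at least $p_0>0$. Then Algorithm 2 returns an exact draw of the state just after the $\ell$th tick. Its expected number of operations is
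\[
O\big(p_0^{-1}\,qR\,(\ell/M+\log M)\log^4M\big).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:exact}, the algorithm can be coupled with a single trajectory of the urn. Each round draws $L\sim\mathrm{Poisson}(\mu)$, independently of the future of the trajectory given the past, and advances by $L$ interactions if $L\le\ell$. Here $\ell$ is the number of ticks still required. The final tick can then occur only as the last interaction of a leap. So the algorithm stops exactly at that tick.

Since $r!/r^r\le(M)_r/M^r\le1$,
\[
e^{-r}\theta_0\min(\ell,M)\le\mu\le\ell/2.
\]
By Markov's inequality, the expected number of ticks gained in a round is at least
\[
p_0\,\E[L;L\le\ell]=p_0\,\mu\,\mathbb P(L\le\ell-1)\ge p_0\mu/2.
\]
Let $\Phi(\ell)=\sum_{j=1}^\ell1/\min(j,M)$. Each tick gained lowers $\Phi$ by at least $1/\min(\ell,M)$. Hence each round lowers it by at least $p_0e^{-r}\theta_0/2$ in conditional expectation. Initially $\Phi\le1+\log M+\ell/M$. By optional stopping, the expected number of rounds is $O(p_0^{-1}q(\ell/M+\log M))$. By Lemmas~\ref{lem:exc}--\ref{lem:accept} and Wald's identity, each round has conditional expected cost $O(R\log^4M)$.
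\end{proof}

\section{Cluster leaping for reaction networks}\label{sec:networks}

A reaction network differs from the urn in two ways: its population changes, and it runs in continuous time. Ticks deal with both. They also allow more general rates than \eqref{eq:mass}.

\begin{assumption}[Kinetics]\label{ass}
The rates are
\begin{equation}\label{eq:rates}
a_j(x)=\frac{V\kappa_j\varphi_{\alpha_j}(x)}{1+\sum_l\gamma_l\varphi_{\delta_l}(x)},
\end{equation}
with $V\ge1$, $\kappa_j>0$ and $\gamma_l\ge0$. The pairs $(\alpha_j,\beta_j)$ are distinct, as are the $\delta_l\in\N^d$, and $|\alpha_j|,|\beta_j|,|\delta_l|\le b$ for some integer $b\ge1$. The process started from $x_0$ does not explode on $[0,T]$.
\end{assumption}

Write $\kappa=\sum_j\kappa_j$ and $\gamma=\sum_l\gamma_l$. Mass action is the case $\gamma=0$.

\begin{remark}
Suppose that each rate is a mass-action rate multiplied by a ratio of polynomials in $x/V$, with nonnegative coefficients and a denominator that is positive at $0$. This includes Michaelis--Menten and Hill rates. Put all rates over a common denominator, and expand using $(x_i/V)\varphi_\alpha=\varphi_{\alpha+e_i}+(\alpha_i/V)\varphi_\alpha$, where $e_i$ is a unit vector. Treat each term of a numerator as a separate reaction, whose additional reactants are returned unchanged. This gives \eqref{eq:rates}, with $b$, $\kappa$ and $\gamma$ bounded uniformly in $V\ge1$.
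\end{remark}

The simulation proceeds in \emph{stages}. For a stage starting from $x$, set
\begin{equation}\label{eq:stage}
m=\Big\lceil\frac{V+|x|}{2b}\Big\rceil,\qquad M=2(|x|+bm),\qquad r=2b.
\end{equation}
There are $q=d+2$ colours: the species, \emph{fresh} and \emph{waste}. The urn starts with the $|x|$ molecules and $M-|x|$ fresh balls. Define
\[
\Lambda_j=\kappa_jV^{1-|\alpha_j|}(M-b)_{|\alpha_j|},\quad \Lambda=\sum_j\Lambda_j,\qquad
H_l=\gamma_lV^{-|\delta_l|}(M-b)_{|\delta_l|},\quad H=\sum_lH_l.
\]
Say that a tuple of balls \emph{spells} $\alpha$ if its first $|\alpha|$ balls are the molecules of $\alpha$, in increasing order of species.

An interaction changes nothing unless its last $b$ balls are all fresh. If they are, it makes one of the following choices.
\begin{itemize}
\item With probability $\Lambda_j/\{\Lambda(1+H)\}$ it chooses reaction $j$. If the tuple spells $\alpha_j$, the reaction fires: those reactants become waste, and the last $b$ balls become the products $\beta_j$, padded with waste. Otherwise the last $b$ balls become waste.
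\item With probability $H_l/(1+H)$ it chooses the denominator term $l$. If the tuple spells $\delta_l$, the last $b$ balls become waste. Otherwise nothing changes.
\end{itemize}
A rule is a tick if it uses up fresh balls.

\begin{lemma}\label{lem:tick}
Before the $m$th tick, each interaction is a tick with probability at least $2^{-b}/(1+H)$. If the current molecule counts are $x'$, the next tick fires reaction $j$ with probability $a_j(x')/\Lambda$.
\end{lemma}

\begin{proof}
At least $M-|x|-b(m-1)=M/2+b$ balls are fresh. So the last $b$ balls are all fresh with probability at least $2^{-b}$. Given these balls, the first $b$ form a uniform tuple from the other $M-b$ balls, which include all the molecules. They spell $\alpha$ with probability $V^{|\alpha|}\varphi_\alpha(x')/(M-b)_{|\alpha|}$. The conditional probabilities of firing $j$ and of a tick are therefore
\[
\frac{V\kappa_j\varphi_{\alpha_j}(x')}{\Lambda(1+H)}
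\qquad\text{and}\qquad
\frac{1+\sum_l\gamma_l\varphi_{\delta_l}(x')}{1+H}.
\]
The second expression gives the first claim. Interactions that are not ticks leave the urn unchanged, so the ratio of the two expressions gives the second claim.
\end{proof}

\begin{description}
\item[Algorithm 3:] \emph{Cluster leaping for reaction networks.}
\item[\it Input:] a horizon $T$ and an initial state $x_0$.
\item[\it Initialise:] Set $t=0$ and $x=x_0$.
\item[\it Iterate:] While $t<T$,
\begin{enumerate}
\item build the urn and its rules for a stage starting from $x$;
\item draw $\tau$ from the gamma law with shape $m$ and rate $\Lambda$;
\item if $t+\tau\le T$ set $\ell=m$; otherwise draw $\ell\sim\mathrm{Binomial}(m-1,(T-t)/\tau)$;
\item run Algorithm 2 for $\ell$ ticks, let $x$ be the resulting molecule counts, and add $\tau$ to $t$.
\end{enumerate}
\item[\it Output:] the state $x$.
\end{description}

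\section{Exactness and cost for reaction networks}\label{sec:main}

Put
\[
c(x)=1+|x|/V,\qquad g(x)=\big(1+\gamma\,c(x)^b\big)\log^5(1+V+|x|).
\]

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, Algorithm 3 terminates almost surely, and its output has exactly the law of $X_T$. Its expected number of operations is at most
\begin{equation}\label{eq:main}
C\,d^{2b+1}\Big\{g(x_0)+\kappa\,\E\int_0^Tc(X_t)^{b-1}g(X_t)\,\mathrm dt\Big\},
\end{equation}
where $C$ depends only on $b$.
\end{theorem}

For $\gamma=0$ and $c(X_t)\le c$, this is \eqref{eq:headline}. By the Markov property, successive calls give the exact joint law at any finite set of times.

\begin{proof}
\emph{Exactness.} Within a stage, place the ticks at the points of an independent Poisson process of rate $\Lambda$. By Lemma~\ref{lem:tick}, reaction $j$ then fires at rate $a_j$. The stage ends at its $m$th tick, which is a stopping time. Concatenating the stages gives a process with the rates of $X$, up to any accumulation point of the ticks. On a bounded set of states the values of $\Lambda$ are bounded. An accumulation point in $[0,T]$ would therefore require an explosion, which is excluded. So the process is a copy of $X$, and there are finitely many stages.

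A stage lasts for the time $\tau$ drawn in step 2. Given $\tau$, its first $m-1$ ticks occur at independent uniform times. Step 3 thus draws the number of its ticks that occur by time $T$, and Theorem~\ref{thm:urn} supplies the state after them.

\emph{Cost of a stage.} Let the stage start from $x$. By \eqref{eq:stage}, $V\le M\le CVc(x)$ and $m\ge Vc(x)/(2b)$. Hence
\begin{equation}\label{eq:stagebounds}
H\le C\gamma\,c(x)^b,\qquad \Lambda/m\le C\kappa\,c(x)^{b-1}.
\end{equation}
There are at most $q^{2b}$ rules that change nothing. Any other rule is determined by its first $b$ input colours, its last $b$ output colours, and the number of reactants consumed. So $R\le Cd^{2b}$, and the rules can be listed in $Cd^{2b}$ operations. Since $\ell\le m\le M$, Theorem~\ref{thm:urn} and Lemma~\ref{lem:tick} bound the conditional expected cost of the stage by $Cd^{2b+1}g(x)$.

\emph{Summing over stages.} Let $x^{(1)}=x_0,x^{(2)},\dots$ be the starting states of the stages. Each tick changes the population by at most $b$. It follows from \eqref{eq:stage} that $g(x^{(i+1)})\le Cg(x^{(i)})$, and that $c(X_t)\ge c(x^{(i)})/2$ before the last tick of stage $i$. The first inequality gives
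\[
\sum_{\text{all stages}}g(x^{(i)})\le g(x_0)+C\sum_{\text{stages completed by }T}g(x^{(i)}).
\]
Charge $g(x^{(i)})/m$ to each tick of stage $i$. The last sum is at most the total charge up to time $T$. Charges accrue at mean rate $g(x^{(i)})\Lambda/m$. By \eqref{eq:stagebounds} and the second inequality, this rate is at most $C\kappa\,c(X_t)^{b-1}g(X_t)$. Taking expectations proves \eqref{eq:main}.
\end{proof}

A standard growth condition controls the integral in \eqref{eq:main}.

\begin{cor}\label{cor:growth}
Consider rates of the form \eqref{eq:rates}, with $d$, $b$, $\kappa$, $\gamma$ and $|x_0|/V$ bounded uniformly in $V$. Suppose that, for some fixed $\omega\in(0,\infty)^d$ and $C_0$, the reactions that increase $\omega\cdot x$ have total rate at most $C_0(V+|x|)$. Then for each fixed $T$, Algorithm 3 samples $X_T$ exactly in $O(\log^5(2V))$ expected operations.
\end{cor}

\begin{proof}
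Let $f(x)=1+\omega\cdot x/V$, which is comparable to $c(x)$. Upward jumps of $f$ have size $O(1/V)$ and total rate $O(Vf)$. So for every $j\ge1$ the generator satisfies $\mathcal Lf^j\le C_jf^j$, uniformly in $V$. Dynkin's formula, stopped on leaving finite sets, and Gronwall's inequality give non-explosion and $\E f(X_t)^j\le f(x_0)^je^{C_jt}$. Finally $g(x)=O(c(x)^{b+1}\log^5(2V))$. Apply Theorem~\ref{thm:main}.
\end{proof}

Under mass action, the condition holds whenever no reaction with two or more reactants increases $\omega\cdot x$. This covers closed chemical systems, SIR epidemics and the Lotka--Volterra model.

\section{Extensions}\label{sec:ext}

The exact algorithm for diffusions produces a skeleton that can later be filled in at arbitrary times \cite{beskos}. Cluster leaping has the same property if we store the full census. The cost is higher, but is still smaller than any power of $V$.

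\begin{theorem}\label{thm:path}
Fix $T$ and a network satisfying Assumption~\ref{ass}. Let $V\ge16$, and suppose that $c(X_t)$ is bounded on $[0,T]$ by a constant independent of $V$. There is an algorithm that answers any adaptively chosen sequence of queries $t\in[0,T]$ with the values $X_t$ of one exact trajectory. The set-up and each query take at most $Z$ operations, where
\[
\E Z\le\exp\big(C\sqrt{\log V}\,\log\log V\big)=V^{o(1)}
\]
and $C$ does not depend on $V$.
\end{theorem}

\begin{proof}
Here $M$ is comparable to $V$, and the expected number of stages is bounded by the charging argument above. Take $K=\lceil\sqrt{\log M}\,\rceil$, and replace $\theta_0$ by $\theta_0M^{-1/(K+1)}$. By \eqref{eq:nu}, trees with $k>K$ still have $\nu(k,v)\le2^{-k}$. So Lemmas~\ref{lem:exc} and~\ref{lem:accept} remain valid. The bound on the number of rounds is multiplied by at most $e^{\sqrt{\log M}}$.

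A diagram is specified by the rule of each gate and the source of each input. There are therefore at most $K\{R(rK+1)^r\}^K=e^{O(K\log K)}$ small diagrams. Draw each $N_D$ directly, and store the census of every leap that is applied.

By Lemma~\ref{lem:census}, the order of the interactions in a leap can be generated as follows. Give each cluster with $k$ gates $k$ independent uniform marks in $(0,1)$, assigned to its gates in increasing order. Then sort all gates by their marks.

We reveal the marks only as needed. For a dyadic interval $J$, each cluster contributes a word, namely the list of rules of its gates with marks in $J$. Store the multiplicity of each nonempty word. If $J$ has not yet been split, then given everything revealed so far, the marks of each word are uniform order statistics on $J$, independently across words. To split $J$ in half, cut each word of length $j$ after a $\mathrm{Binomial}(j,1/2)$ number of letters. This takes one multinomial draw for each distinct word. Every word is a consecutive part of a small diagram or of an exceptional cluster. So each split costs at most $e^{O(K\log K)}(1+S)^{O(1)}$, where $S$ is the number of exceptional gates. By Lemmas~\ref{lem:exc} and~\ref{lem:accept}, $S$ has bounded moments conditionally on acceptance.

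To find the state after a given tick, descend to a dyadic interval that contains that gate alone, adding up the effects of the intervals to its left. The depth is at most $1+\log_2(1/\eta)$, where $\eta$ is the smallest gap between marks, or $1$ if there is only one mark. There are at most $M$ marks, so given the census this bound has mean $O(\log M)$.

The clock times of the ticks in a stage are uniform order statistics, apart from the last tick of a completed stage. Reveal them by the same binomial splitting, and draw a time explicitly once it is alone in its interval. This converts a query time into a tick number. Finally, let $Z$ be the set-up cost plus the sum of these bounds over all rounds and stages. Summing conditional expectations gives the bound on $\E Z$.
\end{proof}

The same structure returns the time and the state of any numbered tick. The exact time of entry into an absorbing set, such as the end of an epidemic, can therefore be found by bisection over the ticks.

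\section{Discussion}\label{sec:disc}

We have shown that exact simulation of a reaction network need not cost a power of the population size. The samples carry no weights, so there are no negative weights to handle and no need for resampling over long horizons.

The cost remains linear in $\kappa T$, so the method does not remove stiffness. Some such dependence appears unavoidable for general networks. A Turing machine with $s$ tape cells can be written as a bimolecular network with $O(s)$ species, in which a head molecule reacts with a cell molecule once per unit time on average. A sampler whose bit complexity was polynomial in $d$ and $\log(\kappa T)$ would then place PSPACE in BPP. Soloveichik \cite{soloveichik} develops related obstructions for approximate simulation.

The results are theoretical. We count real-arithmetic operations, we have not optimised the constants or the power of the logarithm, and we report no experiments. In practice it may be best to fix a small $K$ and take $\theta$ of order $M^{-1/(K+1)}$, as in Section~\ref{sec:ext}. Up to logarithms, $K=1$ gives the square-root cost of collision-free batching, while $K=2$ and $K=3$ already give $V^{1/3}$ and $V^{1/4}$.

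Two questions remain open. One is whether the cost in Theorem~\ref{thm:path} can be made polylogarithmic. The other is whether transition probabilities and bridges between prescribed states, which are needed for likelihood-based inference, can be handled at a similar cost.

\end{document}
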